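\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{cors}[dfs]{Corollary}
\newtheorem{qus}[dfs]{Question}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\drr}{\mathrm{drr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\JS}{\mathcal{Z}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Dimension growth with prescribed invariant]{Flat dimension growth with prescribed K-theory and traces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nuclear $C^*$-algebras, radius of comparison, Elliott invariant}
\subjclass[2020]{Primary 46L35, Secondary 46L80}

\begin{abstract}
Toms showed that the dimension-rank ratio takes every value in $[0,\infty]$ on simple unital AH algebras of stable rank one. We show that it still does so when K-theory and traces are prescribed. Let $B$ be any unital, finite, classifiable $C^*$-algebra and let $r\in[0,\infty]$. We embed $B$ in a simple unital ASH algebra $A$ of stable rank one and radius of comparison $r$, so that the inclusion is an isomorphism on Elliott invariants. If $B$ is AH with slow dimension growth, then $A$ is AH with dimension-rank ratio $2r$. In particular, the CAR algebra and the Jiang-Su algebra each share their Elliott invariant with a continuum of pairwise non-isomorphic simple, nuclear, monotracial $C^*$-algebras of stable rank one.
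\end{abstract}

\maketitle

\section{Introduction}

Tensorial absorption of the Jiang-Su algebra $\JS$ marks the boundary of Elliott's classification programme. In this paper a $C^*$-algebra is called {\it classifiable} if it is unital, finite, simple, separable, nuclear and $\JS$-stable, and satisfies the UCT. Such an algebra $B$ is determined, among algebras of its kind, by its Elliott invariant $\Ell(B)$, which consists of the scaled ordered group $\mathrm{K}_0B$, the group $\mathrm{K}_1B$, the simplex $\mathrm{T}(B)$ of tracial states, and the pairing of traces with $\mathrm{K}_0B$ (\cite{GLN}, \cite{EGLN}, \cite{TWW}, \cite{CETWW}). The hypothesis of $\JS$-stability cannot be dropped (\cite{R2}, \cite{To1}, \cite{To3}). The counterexamples, however, are built for particular invariants. They leave open the possibility that some invariants, such as those of the CAR algebra or of $\JS$, force $\JS$-stability, at least for algebras of stable rank one. We shall see that no invariant does.

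The failure of $\JS$-stability will be measured by two numbers introduced in \cite{To2}. Recall that a {\it semi-homogeneous} algebra is a finite direct sum of algebras $p(\mathrm{C}(X)\otimes\mathcal{K})p$, with $X$ compact and $p$ a projection of constant rank. Inductive limits of sequences of these are {\it AH algebras}, and limits of subhomogeneous algebras are {\it ASH algebras}.

\begin{dfs}[Toms, \cite{To2}]
The dimension-rank ratio $\drr(A)\in[0,\infty]$ of a unital AH algebra $A$ is the infimum of
\[
\limsup_{i\to\infty}\ \max_l\ \frac{\dim X_{i,l}}{\rank p_{i,l}}
\]
over all unital decompositions $A=\lim_i\bigoplus_l p_{i,l}(\mathrm{C}(X_{i,l})\otimes\mathcal{K})p_{i,l}$.
\end{dfs}

\noindent
A simple $A$ has {\it slow dimension growth} if some decomposition gives the value zero. We extend a tracial state $\omega$ to matrix algebras using the unnormalised matrix trace, put $d_\omega(a)=\lim_n\omega(a^{1/n})$ for positive $a$, and write $a\precsim b$ if $v_n^*bv_n\to a$ for some sequence $(v_n)$. All our algebras are nuclear, so their quasi-traces are traces (\cite{Ha}).

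\begin{dfs}[Toms, \cite{To2}]
A unital, nuclear, stably finite $C^*$-algebra $A$ has $s$-comparison if $a\precsim b$ whenever $a,b\in\M_\infty(A)^+$ satisfy $d_\omega(a)+s<d_\omega(b)$ for all $\omega\in\mathrm{T}(A)$. The radius of comparison $\rc(A)\in[0,\infty]$ is the infimum of all such $s>0$.
\end{dfs}

Theorem 5.1 of \cite{To2} provides, for each $c\in[0,\infty]$, a simple unital AH algebra of stable rank one with $\drr=c$. The value $c$ is detected there by perforation in $\mathrm{K}_0$. Later work of Toms showed that $\rc\le\drr/2$, and that $\rc$ can vary among algebras having one particular Elliott invariant (\cite{To4}, \cite{To5}). Hirshberg and Phillips separated algebras which agree on both $\Ell$ and $\rc$ (\cite{HP}). These examples use the diagonal connecting maps of Villadsen's first construction (\cite{V1}; see also \cite{ELN}). For simple AH systems with diagonal maps, Elliott and Niu, building on \cite{OAI}, have now proved that $\rc$ is half the mean dimension (\cite{EN}). But such a system has $\rc=0$ as soon as its limit has only countably many extreme traces (\cite{Niu}), so it cannot produce examples with a small invariant. Villadsen's second construction (\cite{V2}) does give a unique trace, and \cite{To1} gives weakly unperforated K-theory, but both yield stable rank at least two.

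Our main result, Theorem \ref{main}, removes all restrictions on the invariant. {\it For every classifiable $B$ and every $r\in[0,\infty]$ there is a simple unital ASH algebra $A\supseteq B$ of stable rank one with $\Ell(A)\cong\Ell(B)$ and $\rc(A)=r$. If $B$ is AH with slow dimension growth, then $A$ is AH and $\drr(A)=2r$.} To our knowledge, it was not previously known whether a simple nuclear algebra with the invariant of a UHF algebra or of $\JS$ can fail to be $\JS$-stable, nor whether one with stable rank one and a unique trace can have $\rc>0$.

We obtain $A$ by attaching contractible spaces to the building blocks of $B$. The idea of hiding a vector bundle from K-theory, by extending it to a positive element over a contractible space, comes from \cite{To3}. Our connecting maps are of two kinds, used alternately. The first are Villadsen's diagonal maps, and they give stable rank one by the nilpotent-matrix argument of \cite{V1} and \cite{EHT}. The second are the new ingredient. They evaluate a function at the base point, except on a few lines whose position varies over a flag manifold. Such a map is nearly a point evaluation on traces, and is homotopic to one, yet it multiplies the degree of a non-zero Chern class exactly as a diagonal map does. Twisting point evaluations by non-trivial bundles goes back to \cite{V2}; here the twisting bundles sum to a trivial one, so that the parameter space can be made contractible. Grassmannians, and a blend of Villadsen's two types of map, are used for a different purpose in \cite{To6}.

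The plan is this: section 2 prepares a decomposition of $B$; section 3 contains the Chern class computation; section 4 constructs $A$ and determines its Elliott invariant and stable rank; section 5 computes its radius of comparison; section 6 collects consequences and questions.

\section{Building blocks}

Representations, and homomorphisms between unital algebras, are unital throughout. For a finite-dimensional representation $\sigma$ we write $|\sigma|$ for its dimension and $\tr_\sigma$ for the associated tracial state. We use two standard facts without comment. First, every tracial state on a unital subhomogeneous algebra lies in the closed convex hull of the $\tr_\sigma$ with $\sigma$ irreducible. Second, a bounded sequence of positive traces, defined on an increasing sequence of unital subalgebras with dense union, has a weak$^*$ limit point which is a trace on the whole algebra.

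\begin{dfs}
Let $Y$ be a finite simplicial complex of dimension at most three, and let $p\in\mathrm{C}(Y)\otimes\mathcal{K}$ be a nowhere zero projection. A block is a unital $C^*$-subalgebra of $H=p(\mathrm{C}(Y)\otimes\mathcal{K})p$ which, for some finite set $Y_0\subseteq Y$, contains every element of $H$ vanishing on $Y_0$.
\end{dfs}

\begin{thms}\label{models}
Every classifiable algebra $B$ is the closure of an increasing union $C_1\subseteq C_2\subseteq\cdots$ of blocks containing $1_B$. An infinite-dimensional, separable, simple, unital AH algebra with slow dimension growth is classifiable, and for such an algebra the $C_l$ may be taken to be of the form $C_l=H$.
\end{thms}

This summarises known results. The first statement follows from classification and the range theorem of \cite[Section 13]{GLN}, which is based on \cite{El}; see also \cite[Section 2.1]{Li}. The models there are injective limits of algebras
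\[
\{(f,a)\in\mathrm{C}([0,1],E)\oplus H'\ |\ f(0)=\beta_0(a),\ f(1)=\beta_1(a)\},
\]
where $E$ is finite-dimensional, $H'$ is semi-homogeneous over a finite complex of dimension at most three, and $\beta_0,\beta_1:H'\to E$ factor through finitely many point evaluations. These algebras are blocks. For the second statement, $\JS$-stability and the reduction to three-dimensional complexes are in \cite{Wi}, \cite{L2} and \cite{Go}, and the connecting maps are made injective in \cite{EGL}. We also recall that a classifiable algebra has stable rank one and $\rc=0$ (\cite{R3}).

A {\it recursive subhomogeneous} algebra (\cite{Ph}) is one built by finitely many pullbacks, each of which attaches an algebra $\mathrm{C}(X_k,\M_{n_k})$ along its restriction to a closed, possibly empty, subset of $X_k$. A block $C$ is of this form. To see this, subdivide $Y$ so that $Y_0$ consists of vertices, begin with the restriction of $C$ to the vertices, and attach the simplices in order of dimension. Each $n_k$ is then the dimension of a representation of $C$.

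\begin{thms}[\cite{To5}, Section 5; \cite{BRTTW}, Section 3.2]\label{upper}
\mbox{}
\begin{enumerate}
\item[(i)] A separable recursive subhomogeneous algebra has radius of comparison at most $\max_k\dim(X_k)/(2n_k)$.
\item[(ii)] If $A$ is a unital inductive limit of such algebras $A_j$, then $\rc(A)\le\liminf_j\rc(A_j)$.
\item[(iii)] If $A$ is a separable unital AH algebra, then $\rc(A)\le\drr(A)/2$.
\end{enumerate}
\end{thms}

From now on we fix a classifiable algebra $B$, blocks $C_l$ as in Theorem \ref{models}, and an {\it extreme} tracial state $\tau$ of $B$. Since $B$ is simple, $\tau$ is faithful.

\begin{lms}\label{ranks}
Let $e\in\bigcup_lC_l$ be positive and non-zero. As $l\to\infty$, the linear dimension of $eC_le$ tends to infinity, and so does the minimum of $\rank\sigma(e)$ over the irreducible representations $\sigma$ of $C_l$.
\end{lms}

\begin{proof}
No non-zero hereditary subalgebra of $B$ is finite-dimensional, which gives the first claim. Given $n$, some $\overline{eC_ie}$ therefore contains $n$ pairwise orthogonal non-zero positive elements. By simplicity, each of them generates $C_l$ as an ideal once $l$ is large. No $\sigma$ then annihilates any of them, so $\rank\sigma(e)\ge n$.
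\end{proof}

The next lemma says that, after a small perturbation, most of $\tau$ is carried by finitely many irreducible representations, each of which resembles $\tau$.

\begin{lms}\label{atoms}
Let $g\in\bigcup_lC_l$ be self-adjoint, let $t<\tau(g)$, and let $0<\epsilon<1$. The following holds for all large $l$. For every finite set $F\subseteq C_l$ there are an injective endomorphism $\rho$ of $C_l$, a finite set $\Lambda$ of pairwise inequivalent irreducible representations of $C_l$, and non-zero positive contractions $g_\lambda\in C_l$, $\lambda\in\Lambda$, such that:
\begin{enumerate}
\item[(i)] $\|\rho(f)-f\|<\epsilon$ for $f\in F$;
\item[(ii)] $\rho(\ker\lambda)g_\lambda=0$ for $\lambda\in\Lambda$, and $\sum_\lambda\tau(g_\lambda)>1-\epsilon$;
\item[(iii)] $\tr_\lambda(g)>t$ for $\lambda\in\Lambda$.
\end{enumerate}
\end{lms}

\begin{proof}
We claim that there are a finite set $F_0$ of contractions in $\bigcup_lC_l$ and a number $0<\delta<\epsilon/2$ with the following property.
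\begin{enumerate}
\item[$(*)$] Suppose that $C_l\supseteq F_0\cup\{g\}$, that $\omega'\le\omega$ are positive traces of norm at most one on $C_l$, that $|\omega-\tau|<2\delta$ on $F_0$, and that $\omega'(g)\le t\,\omega'(1)$. Then $\omega'(1)<\epsilon/2$.
\end{enumerate}
If not, let $F_0$ increase to a dense subset of the unit ball, let $\delta\to0$, and take a weak$^*$ limit point. This gives a positive trace $\omega'\le\tau$ on $B$ with $\omega'(1)\ge\epsilon/2$ and $\omega'(g)\le t\,\omega'(1)$. Since $\tau$ is extreme, $\omega'=\omega'(1)\tau$, which contradicts $\tau(g)>t$.

Let $C=C_l$ contain $F_0\cup\{g\}$, with $Y$, $Y_0$, $p$ and $H$ as in the definition of a block, and let $F\subseteq C$ be finite. Extending $\tau|_C$ to a state of $H$ and restricting to the centre gives a probability measure $\mu$ on $Y$. Take a fine subdivision of $Y$ whose vertex set $V$ contains $Y_0$, and write $(y_v)_{v\in V}$ for the barycentric coordinates of $y\in Y$. For $u\ne v$ the sets $\{y\,|\,y_u=sy_v>0\}$, $s>0$, are disjoint, so all but countably many are $\mu$-null. We may thus choose weights $w_v>0$ so that, for almost every $y$, the maximum of the numbers $w_vy_v$ is attained only once. For small $\eta>0$ the open set
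\[
U=\bigcup_{v\in V}\{y\ |\ w_uy_u<(1-\eta)w_vy_v\ \text{for all}\ u\ne v\}
\]
contains $V$ and has $\mu(U)>1-\delta$. Define $\kappa:Y\to Y$ by taking the coordinates $\kappa(y)_v$ proportional to
\[
\big(w_vy_v-(1-\eta)\max_uw_uy_u\big)_+ .
\]
Then $\kappa$ is continuous and $\kappa(U)=V$. It maps every simplex into itself, so it fixes the vertices and, by the usual degree argument, is surjective.

If the subdivision is fine enough, then $p\circ\kappa$ is close to $p$, and the polar decomposition of $(p\circ\kappa)p$ gives a partial isometry $z$ from $p$ to $p\circ\kappa$ which is close to $p$ and equal to $p$ on $V$. Put $\rho(f)=z^*(f\circ\kappa)z$. This is an injective endomorphism of $H$. It preserves $C$, because $\rho(f)-f$ vanishes on $V$. By taking the subdivision fine enough we have $\|\rho(f)-f\|<\delta$ for $f\in F\cup F_0$.

Choose a continuous $h:Y\to[0,1]$ which vanishes off $U$, equals $1$ on $V$, and has $\int h\,d\mu>1-\delta$. It defines a central element of $C$ with $\tau(h)>1-\delta$. The ideal $I=\{f\in C\,|\,f|_V=0\}$ has finite codimension, and $\rho(I)h=0$. For each irreducible representation $\lambda$ of $C/I$, taken up to equivalence, lift the corresponding minimal central projection to a positive contraction $e_\lambda\in C$, and put $g_\lambda=\rho(e_\lambda)h$. Since $(\ker\lambda)e_\lambda\subseteq I$, we have $\rho(\ker\lambda)g_\lambda=0$.

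The positive trace $\omega(f)=\tau(\rho(f)h)$ vanishes on $I$, so $\omega=\sum_\lambda\tau(g_\lambda)\tr_\lambda$. It is within $2\delta$ of $\tau$ on $F_0$, and $\omega(1)>1-\epsilon/2$. By $(*)$, the $\lambda$ with $\tr_\lambda(g)\le t$ have total weight less than $\epsilon/2$. Discard these, and those with $g_\lambda=0$, and let $\Lambda$ consist of the rest.
\end{proof}

\section{Chern classes over contractible spaces}

By a {\it pointed space} we mean a finite CW-complex with a distinguished $0$-cell $*$. Cohomology has rational coefficients. A positive matrix-valued function of constant rank on a compact space has a continuous range projection, to which it is Cuntz equivalent, and so it determines a vector bundle.

\begin{dfs}
Let $X$ be a pointed space and $d\ge0$ an integer. Say that $b\in\mathrm{C}(X,\M_n)^+$ is $d$-essential if there are a finite CW-complex $\Sigma$ and a continuous map $s:\Sigma\to X$ such that $b\circ s$ has constant rank equal to $\rank b(*)$, and its range bundle $E$ has $c_d(E)\ne0$.
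\end{dfs}

\begin{lms}\label{ess}
\mbox{}
\begin{enumerate}
\item[(i)] If $b$ is $d$-essential, $a$ is a constant positive matrix, and $a\precsim b$ over $\mathrm{C}(X)$, then $\rank a\le\rank b(*)-d$.
\item[(ii)] If $b_i$ is $d_i$-essential on $X_i$, $1\le i\le m$, and $a$ is a constant positive matrix, then $b_1(x_1)\oplus\cdots\oplus b_m(x_m)\oplus a$ is $(\sum_id_i)$-essential on $\prod_iX_i$.
\end{enumerate}
\end{lms}

\begin{proof}
In (i), $E$ contains a trivial sub-bundle of rank equal to $\rank a$. Its complement has non-zero $d$-th Chern class, and so has rank at least $d$. For (ii), use the product of the maps $\Sigma_i\to X_i$. The K\"unneth component of the total Chern class in $\bigotimes_iH^{2d_i}(\Sigma_i)$ is $\bigotimes_ic_{d_i}(E_i)\ne0$.
\end{proof}

Let $X$ be a contractible pointed space, and let $1\le D\le m$ be integers. We define in two ways a pointed space $X'$ and, for every $n$, a homomorphism
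\[
\Theta:\mathrm{C}(X,\M_n)\to\mathrm{C}(X',\M_m\otimes\M_n).
\]
The {\it diagonal amplification}, which does not involve $D$, is
\[
X'=X^m,\qquad\Theta(f)(x_1,\ldots,x_m)=\mathrm{diag}(f(x_1),\ldots,f(x_m)).
\]
For the {\it flag amplification}, let $\Fl$ be the manifold of $D$-tuples $\ell=(\ell_1,\ldots,\ell_D)$ of pairwise orthogonal rank one projections in $\M_m$. Put
\[
X'=(X^D\times\Fl)/(\{*\}\times\Fl),
\]
with the collapsed set as base point, and
\begin{equation}\label{flag}
\Theta(f)(x,\ell)=\sum_{i=1}^D\ell_i\otimes f(x_i)+\Big(1_m-\sum_{i=1}^D\ell_i\Big)\otimes f(*).
\end{equation}
This is well defined, since it does not depend on $\ell$ when every $x_i$ is $*$. For the flag amplification we have
\begin{equation}\label{flagbounds}
\dim X'\le D\dim X+2Dm,\qquad\rank\big(\Theta(f)(x,\ell)-1_m\otimes f(*)\big)\le Dn.
\end{equation}

In both cases $X'$ is contractible, because a strong deformation retraction of $X$ onto $*$ induces one of $X'$. Also, $\Theta$ is injective, takes constants to constants, and satisfies $\Theta(f)(*)=1_m\otimes f(*)$.

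\begin{props}\label{chern}
If $b$ is $d$-essential and $d\le D$, then $\Theta(b)$ is $md$-essential, for either amplification.
\end{props}

\begin{proof}
The diagonal case is Lemma \ref{ess}, (ii). For the flag case we may assume $d\ge1$. Let $s:\Sigma\to X$ and $E$ witness that $b$ is $d$-essential, and put $R=\rank E=\rank b(*)$. Consider the map
\[
\Sigma^d\times\Fl\to X',\qquad(y,\ell)\mapsto\big((s(y_1),\ldots,s(y_d),*,\ldots,*),\ell\big).
\]
Let $L_i$ be the line bundle given by $\ell_i$, let $Q$ be the orthogonal complement of $L_1\oplus\cdots\oplus L_d$ in $\mathbb{C}^m$, and let $E_i$ be the pullback of $E$ from the $i$-th copy of $\Sigma$. By (\ref{flag}), the pullback of $\Theta(b)$ has constant rank $mR=\rank\Theta(b)(*)$, and its range bundle is
\[
E'=\bigoplus_{i=1}^d(L_i\otimes E_i)\ \oplus\ Q^{\oplus R}.
\]
With $t_i=c_1(L_i)$ we have
\[
c(L_i\otimes E_i)=\sum_{k=0}^Rc_k(E_i)(1+t_i)^{R-k},\qquad c(Q)\prod_{i=1}^d(1+t_i)=1.
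\]
The K\"unneth component of $c(E')$ in $H^{2d}(\Sigma)^{\otimes d}\otimes H^*(\Fl)$ is therefore
\[
c_d(E)^{\otimes d}\otimes\Big(c(Q)^R\prod_{i=1}^d(1+t_i)^{R-d}\Big)=c_d(E)^{\otimes d}\otimes c(Q)^d.
\]
Since $\rank Q=m-d$ and $d^2+d(m-d)=md$, the corresponding component of $c_{md}(E')$ is $c_d(E)^{\otimes d}\otimes c_{m-d}(Q)^d$.

It remains to see that $c_{m-d}(Q)^d\ne0$. The map from $\Fl$ to the Grassmannian $\mathrm{Gr}(d,m)$ given by $\ell\mapsto\ell_1+\cdots+\ell_d$ is an iterated projective bundle, and so is injective on cohomology. On $\mathrm{Gr}(d,m)$ our class is the Euler class of $Q^{\oplus d}$. The images in $Q$ of the first $d$ basis vectors of $\mathbb{C}^m$ form a section of $Q^{\oplus d}$. This section vanishes only at the span of those vectors, and does so transversally. Hence the Euler class is non-zero.
\end{proof}

\section{Enlarging a classifiable algebra}

Let $C$ be a block, let $\Lambda$ be a finite set of pairwise inequivalent irreducible representations of $C$, and let $X_\lambda$, $\lambda\in\Lambda$, be contractible pointed spaces. The algebra obtained by {\it attaching} the $X_\lambda$ to $C$ is
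\[
\tilde C=\Big\{(c,(f_\lambda))\in C\oplus\bigoplus_{\lambda\in\Lambda}\mathrm{C}(X_\lambda,\M_{|\lambda|})\ \Big|\ f_\lambda(*)=\lambda(c)\ \text{for all}\ \lambda\Big\}.
\]
Let $q:\tilde C\to C$ be the first coordinate map, and let $\iota:C\to\tilde C$ be its section by constant functions. Contracting the $X_\lambda$ shows that $\iota\circ q$ is homotopic to the identity. The algebra $\tilde C$ is recursive subhomogeneous. Each of its irreducible representations either factors through $q$ or is evaluation at a point of some $X_\lambda$. If $C=H$, then each $\lambda$ is evaluation at a point of $Y$, and $\tilde C$ is semi-homogeneous, its spectrum being $Y$ with the $X_\lambda$ glued on at these points.

To obtain a simple limit we must map the attached spaces back into $B$.

\begin{lms}\label{fold}
Let $C=C_i$, and let $\rho$, $\Lambda$, $(g_\lambda)$ and $\epsilon$ be as in Lemma \ref{atoms}. Form $\tilde C$ as above, and let $\mathcal{E}$ be a finite set of non-zero elements of $\tilde C$. There are $l\ge i$, a homomorphism $\alpha:\tilde C\to C_l$, and non-zero positive contractions $g'_\lambda\in C_l$ such that:
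\begin{enumerate}
\item[(i)] $\alpha\circ\iota=\rho$;
\item[(ii)] $\ker\alpha\subseteq\ker q$, and $\alpha(e)\ne0$ for $e\in\mathcal{E}$;
\item[(iii)] $\alpha(\ker(\lambda\circ q))g'_\lambda=0$ for $\lambda\in\Lambda$, and $\sum_\lambda\tau(g'_\lambda)>1-\epsilon$.
\end{enumerate}
\end{lms}

\begin{proof}
Choose finite sets $S_\lambda\subseteq X_\lambda$, each containing $*$, such that every $e\in\mathcal{E}\cap\ker q$ is non-zero at some point of the disjoint union $S$ of the $S_\lambda$. For $x\in S_\lambda$, choose a path $\gamma_x:[0,1]\to X_\lambda$ which equals $*$ on $[0,1/2]$ and ends at $x$.

For $l\ge i$ put
\[
R_\lambda=\{z\in C_l\ |\ \rho(\ker\lambda)z=z\rho(\ker\lambda)=0\}.
\]
These $C^*$-algebras are pairwise orthogonal, as $\ker\lambda+\ker\lambda'=C$ for $\lambda\ne\lambda'$. Each $\rho(c)$ acts as a multiplier of $R_\lambda$ which depends only on $\lambda(c)$. We may therefore write $R_\lambda=\M_{|\lambda|}\otimes R^0_\lambda$, with $\rho(c)$ acting as $\lambda(c)\otimes1$. Since $R_\lambda\supseteq g_\lambda C_lg_\lambda$, Lemma \ref{ranks} shows that $R_\lambda^0$ contains any prescribed number of pairwise orthogonal positive elements of norm one when $l$ is large. By selecting from sufficiently many of them, we find such elements $z_x\in R^0_\lambda$, $x\in S_\lambda$, for which the positive contraction
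\[
y=\sum_{x\in S}1\otimes\min(2z_x,1)
\]
has $\tau(y)$ as small as we please. Note that $y$ commutes with $\rho(C)$.

For $x\in S_\lambda$, let $\psi_x:\M_{|\lambda|}\otimes\mathrm{C}_0((0,1])\to R_\lambda$ be the homomorphism $w\otimes k\mapsto w\otimes k(z_x)$. The $\psi_x$ have orthogonal ranges, and $\rho(c)\psi_x(k)=\psi_x(\lambda(c)k)$ for every $k\in\mathrm{C}_0((0,1],\M_{|\lambda|})$. It follows that
\[
\alpha(f)=\rho(q(f))+\sum_{\lambda\in\Lambda}\sum_{x\in S_\lambda}\psi_x\big(f_\lambda\circ\gamma_x-f_\lambda(*)\big)
\]
defines a homomorphism satisfying (i), and that $\alpha(f)\psi_x(k)=\psi_x((f_\lambda\circ\gamma_x)k)$.

Suppose $\alpha(f)=0$. Since $1$ lies in the spectrum of $z_x$, the last identity shows that $f$ vanishes on $S$. In particular, $c=q(f)$ lies in every $\ker\lambda$, so $\rho(c)^*$ annihilates every $R_\lambda$. Thus $\rho(c^*c)=\rho(c)^*\alpha(f)=0$, and $c=0$. This proves (ii).

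Finally, put $g'_\lambda=(1-y)g_\lambda(1-y)$. Each $\gamma_x$ is constant on $[0,1/2]$, so $\alpha(f)(1-y)=(1-y)\rho(q(f))$. Hence $\alpha(f)g'_\lambda=0$ whenever $\lambda(q(f))=0$. Also $\tau(g'_\lambda)\ge\tau(g_\lambda)-2\tau(y)$. For $\tau(y)$ small enough, the $g_\lambda'$ are non-zero and (iii) holds.
\end{proof}

We now construct the inductive system. Fix $r\in(0,\infty]$, and put
\[
r_j=\min\{r,j\},\qquad\epsilon_j=2^{-j-1}.
\]
The $j$-th stage consists of the following data.
\begin{itemize}
\item A block $B_j=C_{l_j}$, with $\rho_j$, $\Lambda_j$ and $(g_\lambda)_{\lambda\in\Lambda_j}$ satisfying (i) and (ii) of Lemma \ref{atoms} for $\epsilon_j$ and a finite set $F_j\subseteq B_j$. For $\lambda\in\Lambda_j$ we put $D_\lambda=\lfloor r_j|\lambda|\rfloor$.
\item For each $\lambda\in\Lambda_j$, a contractible pointed space $X_\lambda=P_\lambda\cup K_\lambda$. Here $P_\lambda$ is a contractible pointed space, and
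\[
K_\lambda=\big((S^2)^{D_\lambda}\times[0,1]\big)/\big((S^2)^{D_\lambda}\times\{1\}\big)
\]
is a cone whose vertex is glued to the base point of $P_\lambda$. The base point of $X_\lambda$ lies in $(S^2)^{D_\lambda}\times\{0\}$.
\item The algebra $A_j$ obtained by attaching the $X_\lambda$ to $B_j$, with its maps $\iota_j$ and $q_j$, and a finite set $G_j\subseteq A_j$.
\end{itemize}
The finite sets are only for bookkeeping. We fix dense sequences in $B_i$ and $A_i$ as these algebras appear. The set $F_j$ consists of the elements $\rho_{j-1}\circ\cdots\circ\rho_n(f)$, where $i\le n\le j$ and $f$ is among the first $j$ terms of the sequence for $B_i$; for $n=j$ this means $f$ itself. The set $G_j$ consists of the images in $A_j$ of the first $j$ terms of the sequences for $A_1,\ldots,A_j$.

To begin, apply Lemma \ref{atoms} with $g=1$ and $t=0$, and let each $P_\lambda$ be a point. By Lemma \ref{ranks} we may take $l_1$ so large that every representation of $B_1$ has dimension at least $1/r_1$. Then $D_\lambda\ge1$ at every stage.

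Suppose that stage $j$ has been built. Let $\mathcal{E}_j$ be the set of non-zero elements among
\[
(|f|-1/2)_+,\qquad(\epsilon_j-|f|)_+,\qquad f\in G_j.
\]
Lemma \ref{fold}, applied to $\mathcal{E}_j$, gives $\alpha_j:A_j\to C_l$ and elements $g'_\lambda$. Let $M$ be the largest dimension of an irreducible representation of $A_j$, and put
\[
N=\sum_{\lambda\in\Lambda_j}|\lambda|,\qquad L=3+MN\,\#\mathcal{E}_j+\sum_{\lambda\in\Lambda_j}D_\lambda\big(|\lambda|+\dim X_\lambda\big).
\]
Choose $l_{j+1}>l$ so large that $B_{j+1}=C_{l_{j+1}}$ has the following properties.
\begin{enumerate}
\item[(a)] Every irreducible representation $\sigma$ of $B_{j+1}$ satisfies $\epsilon_j|\sigma|\ge L$, $\rank\sigma(\alpha_j(e))\ge N$ for $e\in\mathcal{E}_j$, and $\rank\sigma(g'_\lambda)\ge L$ for $\lambda\in\Lambda_j$.
\item[(b)] For $f\in G_j$, the element $\alpha_j(f)$ is within $\epsilon_j$ of an invertible element of $B_{j+1}$.
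\item[(c)] The conclusion of Lemma \ref{atoms} holds for $g=\sum_\lambda g'_\lambda$, $t=1-\epsilon_j$ and $\epsilon=\epsilon_{j+1}$.
\end{enumerate}
Here (a) is possible by Lemma \ref{ranks}, and (b) because $B$ has stable rank one. We regard $\alpha_j$ and $\rho_j$ as maps into $B_{j+1}$. Applying (c) to $F_{j+1}$ yields $\rho_{j+1}$, $\Lambda_{j+1}$ and $(g_\sigma)_{\sigma\in\Lambda_{j+1}}$.

Fix $\sigma\in\Lambda_{j+1}$, and decompose $\sigma\circ\alpha_j$ into irreducible summands. The $(\lambda\circ q_j)$-isotypic subspace contains the range of $\sigma(g'_\lambda)$. Each of these subspaces thus has dimension at least $L$ by (a), and together they have dimension greater than $(1-\epsilon_j)|\sigma|$ by (c). For each $e\in\mathcal{E}_j$, mark at most $N$ summands on which $e$ has total rank at least $N$. The marked summands have total dimension at most $MN\,\#\mathcal{E}_j$. Let $m_{\sigma\lambda}$ be the number of unmarked copies of $\lambda\circ q_j$, and let $\nu_\sigma$ be the sum of all the other summands. After replacing $\sigma$ by an equivalent representation, we have
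\[
\sigma\circ\alpha_j=\bigoplus_{\lambda\in\Lambda_j}\big(1_{m_{\sigma\lambda}}\otimes(\lambda\circ q_j)\big)\ \oplus\ \nu_\sigma,
\]
where
\begin{equation}\label{mult}
m_{\sigma\lambda}\ge D_\lambda,\qquad|\nu_\sigma|\le2\epsilon_j|\sigma|,\qquad\rank\nu_\sigma(e)\ge N\quad(e\in\mathcal{E}_j).
\end{equation}

Let $(X'_{\sigma\lambda},\Theta_{\sigma\lambda})$ be the amplification of $X_\lambda$ with $m=m_{\sigma\lambda}$ and $D=D_\lambda$. We use the {\it diagonal} amplification when $j$ is odd and the {\it flag} amplification when $j$ is even. Put $P_\sigma=\prod_\lambda X'_{\sigma\lambda}$. This determines $X_\sigma$ and $A_{j+1}$. Define $\phi_j:A_j\to A_{j+1}$ by $q_{j+1}\circ\phi_j=\alpha_j$ and
\begin{equation}\label{phi}
\phi_j(f)_\sigma(x)=
\begin{cases}
\bigoplus_{\lambda}\Theta_{\sigma\lambda}(f_\lambda)(x_\lambda)\oplus\nu_\sigma(f),&x=(x_\lambda)\in P_\sigma,\\
\sigma(\alpha_j(f)),&x\in K_\sigma.
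\end{cases}
\end{equation}
The two formulas agree at the vertex of the cone, and the second gives the required value at the base point of $X_\sigma$. So $\phi_j$ is a homomorphism. It is injective, because $\ker\alpha_j\subseteq\ker q_j$ and the $\Theta_{\sigma\lambda}$ are injective. Since the $\Theta_{\sigma\lambda}$ preserve constants,
\begin{equation}\label{comm}
\phi_j\circ\iota_j=\iota_{j+1}\circ\rho_j.
\end{equation}

This completes the induction. Put $A=\lim_j(A_j,\phi_j)$ and $B'=\lim_j(B_j,\rho_j)$. We regard the $A_j$ as subalgebras of $A$. By (\ref{comm}), the $\iota_j$ embed $B'$ unitally in $A$.

\begin{props}\label{invariant}
The algebra $B'$ is isomorphic to $B$. The inclusion $B'\subseteq A$ induces isomorphisms of Murray-von Neumann semigroups and of Elliott invariants.
\end{props}

\begin{proof}
The first statement is Elliott's approximate intertwining. By the choice of the $F_j$, the sequence $(\rho_{j-1}\circ\cdots\circ\rho_i(f))_j$ is Cauchy in $B$ for a dense set of $f\in B_i$, and hence for all $f\in B_i$. The limits define an isometric homomorphism $B'\to B$. If $f$ belongs to the dense sequence for $B_i$ and $n$ is large, then $\lim_j\rho_{j-1}\circ\cdots\circ\rho_n(f)$ is within $\sum_{j\ge n}\epsilon_j$ of $f$. So this homomorphism is onto.

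Each $\iota_j$ is a homotopy equivalence. The Murray-von Neumann semigroup and $\mathrm{K}_1$ are homotopy invariant and continuous, so the inclusion is an isomorphism on both, and hence on scaled ordered $\mathrm{K}_0$.

It remains to prove that restriction $\mathrm{T}(A)\to\mathrm{T}(B')$ is bijective; compatibility with the pairing is then automatic. Given $\omega\in\mathrm{T}(B')$, any limit point of the traces $\omega|_{B_j}\circ q_j$ on $A_j$ extends $\omega$, so restriction is onto. Now let $j$ be even and $f\in A_j$. The element $\phi_j(f)-\iota_{j+1}(\alpha_j(f))$ lies in $\ker q_{j+1}$ and has norm at most $2\|f\|$. By (\ref{flagbounds}) and (a), its rank at each point of $X_\sigma$ is at most $\sum_\lambda D_\lambda|\lambda|\le\epsilon_j|\sigma|$. Therefore
\[
|\omega(f)-\omega(\iota_{j+1}(\alpha_j(f)))|\le2\epsilon_j\|f\|,\qquad\omega\in\mathrm{T}(A).
\]
Fixing $f\in\bigcup_iA_i$ and letting $j\to\infty$ through even values, we see that $\omega$ is determined by its restriction to $B'$.
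\end{proof}

\begin{props}\label{simple}
The algebra $A$ is simple and has stable rank one.
\end{props}

\begin{proof}
Let $I$ be a non-zero closed ideal of $A$. Since $\bigcup_jG_j$ is dense, there is $f$ in some $G_j$ such that $|f|$ is within $1/3$ of a positive element of $I$ of norm one. Then $e=(|f|-1/2)_+$ belongs to $I\cap\mathcal{E}_j$. By (a), (\ref{mult}) and (\ref{phi}), no irreducible representation of $A_{j+1}$ annihilates $\phi_j(e)$. Hence $1\in I$.

The sets $G_j$ increase. For the stable rank it is thus enough to show that, for odd $j$, every non-invertible $f\in G_j$ is within $2\epsilon_j$ of an invertible element of $A_{j+1}$. As $A_j$ is finite, $|f|$ is not invertible, and so $(\epsilon_j-|f|)_+\in\mathcal{E}_j$.

Let $\sigma\in\Lambda_{j+1}$. By (\ref{mult}), the matrix $\nu_\sigma(f)$ has at least $N=\sum_\lambda|\lambda|$ singular values less than $\epsilon_j$. It is therefore within $\epsilon_j$ of a matrix $u(0_N\oplus w)v$ with $u$ and $v$ unitary. Make this replacement in (\ref{phi}). Up to left and right multiplication by constant unitaries, the resulting function on $P_\sigma$ is the direct sum of the constant $w$ and the functions
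\[
\mathrm{diag}\big(f_\lambda(x_1),\ldots,f_\lambda(x_{m_{\sigma\lambda}}),0_{|\lambda|}\big),\qquad\lambda\in\Lambda_j.
\]
Each of these becomes nilpotent when multiplied by the cyclic block shift, and so is a limit of invertibles. The matrix $w$ is also such a limit. Hence there is an invertible $h_\sigma\in\mathrm{C}(P_\sigma,\M_{|\sigma|})$ at distance less than $2\epsilon_j$ from $\phi_j(f)_\sigma|_{P_\sigma}$. By (b), there is an invertible $h\in B_{j+1}$ within $\epsilon_j$ of $\alpha_j(f)$.

We join these along the cones. The matrix $\sigma(h)$ and the value of $h_\sigma$ at the vertex of $K_\sigma$ are invertible, and both lie in the open ball of radius $2\epsilon_j$ about $\sigma(\alpha_j(f))$. A complex line through them meets this ball in a convex open planar set, and contains only finitely many singular matrices. So there is a path $\zeta$ of invertible matrices in the ball from the first to the second. Extend $h_\sigma$ over $K_\sigma$ by $h_\sigma(y,t)=\zeta(t)$. Then $(h,(h_\sigma))$ is an invertible element of $A_{j+1}$ within $2\epsilon_j$ of $\phi_j(f)$.
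\end{proof}

\section{The range of the radius of comparison}

\begin{thms}\label{main}
Let $B$ be a classifiable $C^*$-algebra and let $r\in[0,\infty]$. There is a simple, separable, unital ASH algebra $A$, containing $B$ as a unital subalgebra, such that:
\begin{enumerate}
\item[(i)] the inclusion induces isomorphisms of Elliott invariants and of Murray-von Neumann semigroups;
\item[(ii)] $A$ has stable rank one;
\item[(iii)] $\rc(A)=r$.
\end{enumerate}
If $B$ is an AH algebra with slow dimension growth, then $A$ may be taken to be an AH algebra with $\drr(A)=2r$.
\end{thms}

\begin{proof}
For $r=0$ take $A=B$. For $r>0$ take the algebra of section 4. By Propositions \ref{invariant} and \ref{simple}, only $\rc(A)$ and $\drr(A)$ remain to be computed.

\vspace{2mm}
\noindent
{\it The upper bound.} Suppose $r<\infty$, let $j$ be even, and let $\sigma\in\Lambda_{j+1}$. By (\ref{flagbounds}) and (a),
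\[
\dim P_\sigma\le\sum_{\lambda\in\Lambda_j}\big(D_\lambda\dim X_\lambda+2D_\lambda m_{\sigma\lambda}\big)\le L+2r\sum_{\lambda\in\Lambda_j}m_{\sigma\lambda}|\lambda|\le(2r+\epsilon_j)|\sigma|.
\]
The same bound holds for $\dim K_\sigma=2D_\sigma+1$. The simplices from which $B_{j+1}$ is built have dimension at most three, and their matrix sizes are at least $3/\epsilon_j$ by (a). So every piece of the recursive subhomogeneous algebra $A_{j+1}$ has ratio of dimension to matrix size at most $2r+\epsilon_j$. Theorem \ref{upper} gives $\rc(A)\le r$.

If $B$ is AH with slow dimension growth, we use the blocks from the second part of Theorem \ref{models}. The $A_j$ are then semi-homogeneous, and the estimate above gives $\drr(A)\le2r$. In view of Theorem \ref{upper}, (iii), the whole theorem now follows from the inequality $\rc(A)\ge r$.

\vspace{2mm}
\noindent
{\it A positive element of large rank.} Let $0<s<r$. We show that $A$ does not have $s$-comparison. Since $\lceil r_i\rceil\le i$, we can choose $i\ge2$ such that, with $k=\lceil r_i\rceil$,
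\[
t:=k-r_i+9k\epsilon_i<k-s.
\]
Note that $t>0$. Let $\lambda\in\Lambda_i$, so that $D_\lambda\le k|\lambda|$. Over $(S^2)^{D_\lambda}$, take the sum of the Hopf line bundles of the $D_\lambda$ factors and a trivial bundle of rank $k|\lambda|-D_\lambda$. This bundle has $c_{D_\lambda}\ne0$, and it embeds in a trivial bundle of rank $k|\lambda|+D_\lambda\le2k|\lambda|$. Let $e_\lambda:(S^2)^{D_\lambda}\to\M_{2k|\lambda|}$ be the corresponding projection, conjugated by a constant unitary so that $e_\lambda(*)=\lambda(1_k\oplus0_k)$. Define a positive contraction $b\in\M_{2k}(A_i)$ by
\[
q_i(b)=1_k\oplus0_k,\qquad b_\lambda(y,u)=(1-u)e_\lambda(y)+u1\ \ \text{on}\ K_\lambda,\qquad b_\lambda=1\ \ \text{on}\ P_\lambda.
\]
Then $b_\lambda$ is $D_\lambda$-essential. Every irreducible representation $\pi$ of $A_i$ has $\tr_\pi(b)\ge k$, so
\begin{equation}\label{big}
d_\omega(b)\ge\omega(b)\ge k,\qquad\omega\in\mathrm{T}(A).
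\end{equation}

\vspace{2mm}
\noindent
{\it The obstruction persists.} For $j\ge i$ and $\lambda\in\Lambda_j$, write $b_\lambda$ for the $\lambda$-component of the image of $b$ in $\M_{2k}(A_j)$. We claim that $b_\lambda$ is $d_\lambda$-essential for an integer $d_\lambda\le r_i|\lambda|$ satisfying
\begin{equation}\label{defect}
\rank b_\lambda(*)-d_\lambda\le t_j|\lambda|,\qquad\text{where}\quad t_j=k-r_i+\epsilon_i+4k\sum_{n=i}^{j-1}\epsilon_n.
\end{equation}
For $j=i$ take $d_\lambda=D_\lambda$; here we use that $1/|\lambda|\le\epsilon_{i-1}/3\le\epsilon_i$, by (a). Suppose the claim holds for $j$, and let $\sigma\in\Lambda_{j+1}$. As $r_i\le r_j$, we have $d_\lambda\le D_\lambda$ for $\lambda\in\Lambda_j$. Proposition \ref{chern} and Lemma \ref{ess}, (ii), then show that $b_\sigma|_{P_\sigma}$ is $d_\sigma$-essential for
\[
d_\sigma=\sum_{\lambda\in\Lambda_j}m_{\sigma\lambda}d_\lambda\le r_i|\sigma|.
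\]
Since $b_\sigma$ is constant on $K_\sigma$, it is also $d_\sigma$-essential on $X_\sigma$. By (\ref{mult}),
\[
\rank b_\sigma(*)-d_\sigma=\sum_{\lambda}m_{\sigma\lambda}\big(\rank b_\lambda(*)-d_\lambda\big)+\rank\nu_\sigma(b)\le t_j|\sigma|+4k\epsilon_j|\sigma|.
\]
This proves the claim.

Observe that $t_j\le t$ for every $j$, and that elements of $\iota_j(B_j)$ are constant on each $X_\lambda$. Lemma \ref{ess}, (i), and (\ref{defect}) therefore give the following.
\begin{enumerate}
\item[$(**)$] If $j\ge i$, and $c\in\M_k(\iota_j(B_j))$ is a positive contraction with $c\precsim b$ over $A_j$, then $\tr_\lambda(q_j(c))\le t$ for every $\lambda\in\Lambda_j$.
\end{enumerate}

\vspace{2mm}
\noindent
{\it Comparison fails.} The algebra $B'\cong B$ contains $\JS$ unitally, and $\JS$ contains a positive contraction $h$ whose distribution under the unique trace is Lebesgue measure on $[0,1]$ (\cite[Theorem 2.1]{R3}). Since $0<t<k-s$, there is a continuous $\chi:[0,1]\to[0,1]$ such that $t':=k\int_0^1\chi>t$, while $\{\chi>0\}$ has measure less than $(k-s)/k$. Put $a=1_k\otimes\chi(h)\in\M_k(B')$. For every $\omega\in\mathrm{T}(A)$ we have $\omega(a)=t'$ and, by (\ref{big}),
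\[
d_\omega(a)+s<k\le d_\omega(b).
\]

Suppose that $a\precsim b$. Choose $\delta>0$ with $t'-3k\delta>t$. For some $j\ge i$ there are a positive contraction $a'\in\M_k(\iota_j(B_j))$ and a matrix $v$ over $A_j$ with
\[
\|a-a'\|<\delta,\qquad\|v^*bv-a'\|<2\delta.
\]
Then $c=(a'-2\delta)_+$ satisfies $c\precsim b$ over $A_j$ (\cite[Proposition 2.2]{R1}), and $\|c-a\|<3\delta$. By (\ref{comm}), statement $(**)$ applies to $c$ at every stage $n\ge j$. Choose $\lambda_n\in\Lambda_n$ for each $n$, and let $\omega\in\mathrm{T}(A)$ be a limit point of the traces $\tr_{\lambda_n}\circ q_n$. Then $\omega(c)\le t$ by $(**)$. On the other hand, $\omega(c)\ge\omega(a)-3k\delta>t$.

This contradiction shows that $A$ does not have $s$-comparison. As $s\in(0,r)$ was arbitrary, $\rc(A)\ge r$.
\end{proof}

\section{Consequences and questions}

Theorem \ref{main} contains the existence of simple AH algebras of stable rank one with any prescribed dimension-rank ratio (\cite[Theorem 5.1]{To2}), and allows the trace simplex to be chosen freely.

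\begin{cors}
Let $\Delta$ be a non-empty metrisable Choquet simplex and let $c\in[0,\infty]$. There is a simple unital AH algebra $A$ of stable rank one, with the Elliott invariant of an AF algebra, such that $\mathrm{T}(A)\cong\Delta$ and $\drr(A)=2\,\rc(A)=c$.
\end{cors}

\begin{proof}
Apply Theorem \ref{main} to an infinite-dimensional simple unital AF algebra with trace simplex $\Delta$ (\cite{Bl}).
\end{proof}

The uncountable family of \cite[Corollary 5.3]{To2} can likewise be found over every classifiable algebra.

\begin{cors}
For every classifiable $B$ there is a continuum of pairwise non-stably-isomorphic simple unital ASH algebras $A$ of stable rank one such that $\Ell(A)\cong\Ell(B)$ and $A\otimes\JS\cong B$.
\end{cors}

\begin{proof}
Distinct values of $r$ in Theorem \ref{main} give non-isomorphic algebras. A separable algebra has only countably many equivalence classes of projections in its stabilisation, and so is stably isomorphic to only countably many unital algebras. Since $\mathrm{K}_0A\cong\mathrm{K}_0B$ is weakly unperforated, $\Ell(A\otimes\JS)\cong\Ell(A)$ by \cite[Theorem 1]{GJS}. Classification then gives $A\otimes\JS\cong B$.
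\end{proof}

We record the smallest cases separately. Part (iii) below gives a monotracial solution to the conjecture which closes \cite{To2}; that conjecture was first confirmed in \cite{To4}.

\begin{cors}\label{small}
Let $0<r<\infty$. Each of the following exists as a simple unital algebra with a unique trace, stable rank one, and radius of comparison $r$:
\begin{enumerate}
\item[(i)] an ASH algebra with the Elliott invariant of $\JS$ and no projections other than $0$ and $1$;
\item[(ii)] an AH algebra of real rank one with the Elliott invariant of any given infinite-dimensional UHF algebra;
\item[(iii)] an AH algebra $A$ such that the algebras $\M_n(A)$, $n\in\mathbb{N}$, are pairwise non-isomorphic, yet all have the Elliott invariant of the universal UHF algebra.
\end{enumerate}
\end{cors}

\begin{proof}
For (i), take $B=\JS$. The trace of $A$ is faithful and takes integer values on projections.

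For (ii), take $B$ to be the UHF algebra. Stable rank one implies real rank at most one (\cite{BP}). If $A$ had real rank zero, then it would be tracially AF by \cite{L1}, since it has stable rank one and weakly unperforated $\mathrm{K}_0$. This would force $\drr(A)=0$ (\cite[Corollary 4.3]{To2}), whereas $\drr(A)=2r$.

For (iii), take $B$ to be the universal UHF algebra, so that $\M_n(B)\cong B$. Then $\rc(\M_n(A))=r/n$ by \cite[Proposition 6.2]{To2}.
\end{proof}

Two problems are not settled by our construction. By Corollary \ref{small}, (ii), giving $A$ the invariant of an algebra of real rank zero does not give it real rank zero.

\begin{qus}
Is there a simple unital AH algebra of real rank zero with $\drr>0$?
\end{qus}

The AH algebras of Theorem \ref{main} satisfy $\drr=2\,\rc$, but our proof of this depends on their particular connecting maps.

\begin{qus}
Does $\drr(A)=2\,\rc(A)$ hold for every simple unital AH algebra $A$?
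\end{qus}

\begin{thebibliography}{99}

\bibitem{Bl} B. Blackadar, {\it Traces on simple AF $C^*$-algebras}, J. Funct. Anal. {\bf 38} (1980).

\bibitem{BRTTW} B. Blackadar, L. Robert, A. Tikuisis, A. S. Toms and W. Winter, {\it An algebraic approach to the radius of comparison}, Trans. Amer. Math. Soc. {\bf 364} (2012).

\bibitem{BP} L. G. Brown and G. K. Pedersen, {\it $C^*$-algebras of real rank zero}, J. Funct. Anal. {\bf 99} (1991).

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, {\it Nuclear dimension of simple $C^*$-algebras}, Invent. Math. {\bf 224} (2021).

\bibitem{El} G. A. Elliott, {\it An invariant for simple $C^*$-algebras}, in Canadian Mathematical Society 1945--1995, Vol. 3, 1996.

\bibitem{EGL} G. A. Elliott, G. Gong and L. Li, {\it Injectivity of the connecting maps in AH inductive limit systems}, Canad. Math. Bull. {\bf 48} (2005).

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, {\it On the classification of simple amenable $C^*$-algebras with finite decomposition rank, II}, arXiv:1507.03437.

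\bibitem{EHT} G. A. Elliott, T. M. Ho and A. S. Toms, {\it A class of simple $C^*$-algebras with stable rank one}, J. Funct. Anal. {\bf 256} (2009).

\bibitem{ELN} G. A. Elliott, C. G. Li and Z. Niu, {\it Remarks on Villadsen algebras}, arXiv:2209.10649.

\bibitem{EN} G. A. Elliott and Z. Niu, {\it Mean dimension and radius of comparison}, arXiv:2610.11143.

\bibitem{Go} G. Gong, {\it On the classification of simple inductive limit $C^*$-algebras, I: the reduction theorem}, Doc. Math. {\bf 7} (2002).

\bibitem{GJS} G. Gong, X. Jiang and H. Su, {\it Obstructions to $\JS$-stability for unital simple $C^*$-algebras}, Canad. Math. Bull. {\bf 43} (2000).

\bibitem{GLN} G. Gong, H. Lin and Z. Niu, {\it A classification of finite simple amenable $\JS$-stable $C^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. {\bf 42} (2020); see also arXiv:1501.00135.

\bibitem{Ha} U. Haagerup, {\it Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. {\bf 36} (2014).

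\bibitem{HP} I. Hirshberg and N. C. Phillips, {\it Simple AH algebras with the same Elliott invariant and radius of comparison}, arXiv:2312.11203.

\bibitem{Li} X. Li, {\it Every classifiable simple $C^*$-algebra has a Cartan subalgebra}, Invent. Math. {\bf 219} (2020).

\bibitem{L1} H. Lin, {\it Simple AH-algebras of real rank zero}, Proc. Amer. Math. Soc. {\bf 131} (2003).

\bibitem{L2} H. Lin, {\it Locally AH-algebras}, Mem. Amer. Math. Soc. {\bf 235} (2015).

\bibitem{Niu} Z. Niu, {\it Mean dimension and AH-algebras with diagonal maps}, J. Funct. Anal. {\bf 266} (2014).

\bibitem{OAI} OpenAI, {\it Radius of comparison equals half the mean dimension}, preprint, 2026, github.com/openai/math.

\bibitem{Ph} N. C. Phillips, {\it Recursive subhomogeneous algebras}, Trans. Amer. Math. Soc. {\bf 359} (2007).

\bibitem{R1} M. R{\o}rdam, {\it On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. {\bf 107} (1992).

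\bibitem{R2} M. R{\o}rdam, {\it A simple $C^*$-algebra with a finite and an infinite projection}, Acta Math. {\bf 191} (2003).

\bibitem{R3} M. R{\o}rdam, {\it The stable and the real rank of $\JS$-absorbing $C^*$-algebras}, Internat. J. Math. {\bf 15} (2004).

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, {\it Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. {\bf 185} (2017).

\bibitem{To1} A. S. Toms, {\it On the independence of K-theory and stable rank for simple $C^*$-algebras}, J. Reine Angew. Math. {\bf 578} (2005).

\bibitem{To2} A. S. Toms, {\it Flat dimension growth for $C^*$-algebras}, J. Funct. Anal. {\bf 238} (2006); arXiv:math/0510409.

\bibitem{To3} A. S. Toms, {\it On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. {\bf 167} (2008).

\bibitem{To4} A. S. Toms, {\it An infinite family of non-isomorphic $C^*$-algebras with identical K-theory}, Trans. Amer. Math. Soc. {\bf 360} (2008).

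\bibitem{To5} A. S. Toms, {\it Comparison theory and smooth minimal $C^*$-dynamics}, Comm. Math. Phys. {\bf 289} (2009).

\bibitem{To6} A. S. Toms, {\it Schubert calculus and uniform property $\Gamma$}, arXiv:2606.12188.

\bibitem{V1} J. Villadsen, {\it Simple $C^*$-algebras with perforation}, J. Funct. Anal. {\bf 154} (1998).

\bibitem{V2} J. Villadsen, {\it On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. {\bf 12} (1999).

\bibitem{Wi} W. Winter, {\it Nuclear dimension and $\JS$-stability of pure $C^*$-algebras}, Invent. Math. {\bf 187} (2012).

\end{thebibliography}

\end{document}
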